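\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Finite-dimensional spaces with an upper curvature bound]
{Finite-dimensional spaces\\ with an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Curvature bounds, rectifiability, boundary, stratification, geodesic completeness}
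\subjclass[2020]{53C23, 28A75, 54F45}

\begin{abstract}
We develop a structure theory for separable, finite-dimensional spaces with an upper curvature bound, assuming neither geodesic completeness nor local compactness. Each such space decomposes canonically into a homotopically negligible boundary and a rectifiable, stratified interior with Euclidean tangent cones almost everywhere. In the locally compact case, the boundary has smaller dimension than the space, and it is empty if and only if geodesics extend.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Little is known about the local geometry of a general finite-dimensional space with curvature bounded above. Kleiner \cite{Kleiner} characterized its dimension and found embedded Euclidean balls of this dimension; the comparison with the covering dimension was recently completed in \cite{Ldim}. Points with non-contractible punctured neighborhoods are dense \cite{LSch}. More can be said in dimension two \cite{LSt}. On the other hand, there are compact trees of infinite Hausdorff dimension without any manifold points.

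In view of such examples, Lytchak and Nagano \cite{LN} expressed doubt that any further regular structure can be found in general. They assumed that the space is locally compact and that geodesics extend locally. For these \emph{GCBA} spaces, they obtained a rectifiable stratification, an open dense manifold part with a DC-structure, and a canonical measure concentrated on points with Euclidean tangent cones. Their theory was continued in \cite{LNtop}, \cite{Nagano}, and parts of it were transferred to Busemann spaces in \cite{FG}. All these works rest on the extendability of geodesics. This property is lost on passing to convex subsets, such as convex hulls or sublevel sets of convex functions.

We show that a structure theory exists without either assumption. The failure of rectifiability is always of the kind seen in trees: it is confined to a negligible set which generalizes the set of leaves.

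\subsection{Main results}
We call a metric space $X$ \emph{FCBA} if it is separable, has curvature bounded above and has locally finite topological dimension. This class contains all GCBA spaces, and it is closed under taking open subsets and closed convex subsets. We write $\Sigma_x$ and $T_x$ for the space of directions and the tangent cone at $x$.

A point $x\in X$ is a \emph{boundary point} if some direction at $x$ makes an angle of at most $\frac\pi2$ with every direction at $x$. The set of these points is the \emph{boundary} $\partial X$, and its complement is the \emph{interior} $\Int X$. For convex subsets of $\R^n$ these are the relative boundary and the relative interior. The boundary of a tree is its set of leaves, and a GCBA space has no boundary. In general, $\partial X$ need not be closed, and it may be dense.

For $k\geq0$, let $S_k$ be the set of interior points $x$ such that $T_x$ has no direct factor $\R^{k+1}$. These sets exhaust $\Int X$. We put $S_{-1}=\emptyset$.

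\begin{thm}\label{thm:strat}
Let $X$ be FCBA. Then $S_k$ is a countable union of compact sets $K$ which admit biLipschitz embeddings $F:K\to\R^k$.

These charts can be chosen so that every Lipschitz convex function on an open subset of $X$ has, locally on $K$, the form $(\varphi-\psi)\circ F$ with convex functions $\varphi,\psi:\R^k\to\R$.
\end{thm}

For GCBA spaces, the first statement is \cite[Theorem 1.6]{LN}. The part of $X$ left out by Theorem \ref{thm:strat} is invisible to homotopy theory:

\begin{thm}\label{thm:deform}
Let $X$ be FCBA. There is a homotopy $H:X\times[0,1]\to X$ with $H_0=\mathrm{id}$ and $H_t(X)\subset\Int X$ for all $t>0$. If $X$ is $\CAT(0)$, all maps $H_t$ can be chosen $1$-Lipschitz.
\end{thm}

Let $\Reg_k\subset\Int X$ be the set of points whose tangent cone is isometric to $\R^k$. We define the \emph{canonical measure} of $X$ by
$$\mu_X:=\sum_{k=0}^\infty\Hm^k\llcorner\Reg_k\,,$$
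where $\Hm^k$ is the Hausdorff measure. On GCBA spaces this is the measure introduced in \cite{LN}.

\begin{thm}\label{thm:measure}
Let $X$ be FCBA. The Hausdorff dimension of $\Int X$ equals the topological dimension of $X$. For every $k$, $\Hm^k$-almost every interior point $x$ with $\dim T_x\leq k$ lies in $\Reg_k$. The canonical measure is a $\sigma$-finite Borel measure, positive on all non-empty open sets.
\end{thm}

In particular, points with Euclidean tangent cones are dense in every FCBA space. In the top dimension, the description is more precise.

\begin{thm}\label{thm:top}
Let $X$ be FCBA of dimension $n$, with $1\leq n<\infty$.
\begin{enumerate}
\item For every $\epsilon>0$, the set $\Reg_n$ is covered by countably many subsets of $X$ which are $(1+\epsilon)$-biLipschitz equivalent to open subsets of $\R^n$.
\item Every countably $n$-rectifiable subset of $X$ is contained in $\Reg_n$, up to a set of $\Hm^n$-measure zero.
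\item If $X$ is locally compact, then $X\setminus\Reg_n$, and hence $\partial X$, has topological dimension at most $n-1$.
\end{enumerate}
\end{thm}

Thus $X$ has a largest $n$-rectifiable subset, up to null sets, even if its Hausdorff dimension is infinite. The volume of this subset is not continuous in the Gromov--Hausdorff topology, but one inequality survives; compare \cite[Theorem 1.5]{LN}.

\begin{thm}\label{thm:semi}
Let $n\geq1$, and let compact $\CAT(\kappa)$ spaces $X_l$ of dimension at most $n$ converge to a compact space $X$ in the Gromov--Hausdorff topology. Then
$$\Hm^n(\Reg_n(X))\leq\liminf_{l\to\infty}\Hm^n(\Reg_n(X_l))\,.$$
\end{thm}

We turn to spaces without boundary. The next theorem applies to the complement of the closure of $\partial X$ in any FCBA space. It also applies to all geodesically complete FCBA spaces, locally compact or not.

\begin{thm}\label{thm:manifold}
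An FCBA space without boundary contains an open dense subset which is a Lipschitz manifold of locally constant dimension. This manifold has an atlas in which all Lipschitz convex functions are locally differences of convex functions.
\end{thm}

A finite Euclidean complex of non-positive curvature is geodesically complete exactly if it has no free faces \cite{BH}. The boundary provides such a criterion in general.

\begin{thm}\label{thm:complete}
For a locally compact FCBA space $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is locally geodesically complete, that is, $X$ is GCBA.
\item $\partial X$ is empty.
\item $\Hm^{n-1}(U\cap\partial X)=0$ for every open $U\subset X$ of finite dimension $n\geq1$.
\end{enumerate}
\end{thm}

So all geodesics extend as soon as every direction makes an obtuse angle with some other direction. The condition used so far, non-contractibility of all spaces of directions \cite{LSch}, is sufficient but not necessary. We note two consequences.

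\begin{cor}\label{cor:appl}
A space with curvature bounded above which is locally biLipschitz homeomorphic to a GCBA space is GCBA. A topologically homogeneous FCBA space is a topological manifold.
\end{cor}

\begin{rem}
Separability and finite dimension cannot be omitted from Theorem \ref{thm:strat}. Unlike in the GCBA case, $\mu_X$ need not be locally finite, and the manifold in Theorem \ref{thm:manifold} need not have full measure; see Section \ref{sec:examples}. We do not know whether local compactness is needed in Theorem \ref{thm:top}(3).
\end{rem}

\subsection{Main tool}
The strainers of \cite{LN} exist because small balls in a GCBA space are close to balls in the tangent cones. This fails already for compact trees. We use convex duality instead.

Let $C$ be the Euclidean cone over a $\CAT(1)$ space. A \emph{pole} of $C$ is a vector $v\neq0$ with $\la v,u\ra\geq0$ for all $u\in C$. Thus $x\in\partial X$ if and only if $T_x$ has a pole.

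\begin{thm}\label{thm:cone}
Let $C$ be a separable, finite-dimensional Euclidean cone over a $\CAT(1)$ space. If $C$ has no pole and no direct factor $\R$, then there are $u_1,\dots,u_m\in C$ such that
$$\sum_{i=1}^m\la u_i,v\ra\leq-|v|\qquad\text{for all }v\in C\,.$$
\end{thm}

This inequality is stable under perturbations of the $u_i$. Hence every point of $S_0$ is the unique minimum of a function from a fixed countable family of convex functions, and $S_0$ is countable. Higher strata are treated in the same way, using $k+1$ functions.

\begin{rem}
Several ingredients have predecessors. The inequality in Theorem \ref{thm:cone} is known in statistics as directional stickiness of a mean, see \cite{Sticky}. The averaging which produces an affine function in its proof follows \cite{AB}, \cite{CL}. Our cells are a version of Kleiner's barycentric simplices \cite{Kleiner} and of the inner webs of \cite{AKP}, and Theorem \ref{thm:top}(1) refines the embeddings found in \cite{Kleiner}. The passage to differences of convex functions adapts an idea of Perelman \cite{Per}. Theorem \ref{thm:strat} is analogous to Zaj\'i\v{c}ek's description of the singular sets of convex functions \cite{Zaj}. Under an additional lower Ricci curvature bound, a boundary was studied in \cite{KKK}. For closed negligible sets, a drop of dimension as in Theorem \ref{thm:top}(3) is classical, see \cite{BM}.
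\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:prel} lists the known results which we use. Theorem \ref{thm:cone} is proved in Section \ref{sec:cones}. In Section \ref{sec:cells} we construct the charts and deduce Theorems \ref{thm:strat} and \ref{thm:manifold}. Section \ref{sec:boundary} contains the proofs of Theorems \ref{thm:deform} and \ref{thm:measure}, and Section \ref{sec:complete} those of Theorem \ref{thm:complete} and Corollary \ref{cor:appl}. Sections \ref{sec:top} and \ref{sec:dim} deal with Theorems \ref{thm:top} and \ref{thm:semi}. Examples are collected in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prel}

\subsection{Spaces and cones}
General references are \cite{BH}, \cite{AKP}, and \cite{HW} for dimension theory. $\CAT(\kappa)$ spaces are complete by definition. A space has curvature bounded above if, for some $\kappa$, every point has a $\CAT(\kappa)$ neighborhood. After rescaling, we take $\kappa=1$. Geodesics are shortest paths. Open and closed balls are denoted by $B_r(x)$ and $\bar B_r(x)$.

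A \emph{cone} is the Euclidean cone $T$ over a possibly empty $\CAT(1)$ space $\Sigma$. It is a $\CAT(0)$ space with vertex $0$. We write $|v|=d(0,v)$ and
$$\la v,w\ra=\tfrac12\big(|v|^2+|w|^2-d(v,w)^2\big)=|v|\,|w|\cos\angle(v,w)\,.$$
For a unit vector $v$, the function $-\la v,\cdot\ra$ is the Busemann function of the ray through $v$. Hence every function $\la v,\cdot\ra$ is concave, $|v|$-Lipschitz and positively homogeneous.

A cone is isometric to its own tangent cone at $0$. Therefore, if $T$ has a direct factor $\R^k$, then $T=\R^k\times C$ for a cone $C$. The scalar product of $T$ is then the sum of the scalar products of the factors.

By \cite{Kramer}, the punctured ball $B_r(x)\setminus\{x\}$ in a space $X$ with curvature bounded above is homotopy equivalent to $\Sigma_x$, for small $r$. Thus
\begin{equation}\label{eq:kramer}
H_m(X,X\setminus\{x\})\cong\tilde H_{m-1}(\Sigma_x)\,.
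\end{equation}
At a boundary point, $\Sigma_x$ is contractible, and so the local homology vanishes.

\subsection{Dimension}
By $\dim$ we denote the topological dimension. We use the following facts.

\begin{itemize}
\item[(D1)] The dimension of a separable space with curvature bounded above is the supremum of the dimensions of its compact subsets, and also of its tangent cones. For the cone $T$ over $\Sigma$, we have $\dim T=\dim\Sigma+1$ and $\dim(\R^k\times T)=k+\dim T$. If $\dim\Sigma=0$, then $\Sigma$ is discrete \cite{Kleiner}.
\item[(D2)] Ultralimits of $\CAT(\kappa)$ spaces of dimension at most $n$ have dimension at most $n$, by \cite[Lemma 11.1]{Lbuild} and \cite{Ldim}.
\item[(D3)] In a $\CAT(0)$ space of dimension at most $n$, a set of diameter $D$ has circumradius at most $\sqrt{n/(2n+2)}\cdot D$, see \cite[Theorem 1.3]{CL}. If equality holds for a set of $n+1$ points, its convex hull is a regular Euclidean simplex \cite{LangS}.
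\item[(D4)] If a cone of dimension at most $n$ contains an isometric copy $E$ of $\R^n$ through $0$, then for every unit vector $v$ there is a unit vector $w\in E$ with $\la v,w\ra=-1$, see \cite[Lemma 3.1]{BL}.
\item[(D5)] A separable metric space of dimension $n$ has positive $\Hm^n$-measure \cite{HW}.
\end{itemize}

\subsection{Small spaces}
A \emph{small space} is a separable, finite-dimensional $\CAT(1)$ space $B$ of diameter at most $1$. An FCBA space $X$ is covered by countably many balls $B_r(x)$ such that $B=\bar B_r(x)$ is small. At points of $B_r(x)$, the tangent cones of $B$ and of $X$ coincide. Hence local statements reduce to small spaces.

Let $B$ be small and $x\in B$. The logarithmic map $\log_x:B\to T_x$ is continuous, $|\log_xy|=d(x,y)$, and the positive multiples of the vectors $\log_xy$ are dense in $T_x$. By the upper semicontinuity of angles, $\la\log_xp,\log_xq\ra$ is lower semicontinuous in $(x,p,q)$. This remains true under Gromov--Hausdorff convergence of the spaces.

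For $p\in B$, the function $h_p:=\frac12d(p,\cdot)^2$ is $1$-Lipschitz and strongly convex: its second derivative along unit speed geodesics is at least $\frac12$. A Lipschitz function $f$ on $B$ whose second derivative is at least $c>0$ has a unique minimum point $y$, and $f(z)\geq f(y)+\frac c2d(y,z)^2$ for all $z$. Thus the minimum point depends continuously on the function, with respect to uniform convergence.

We fix a countable dense set $P\subset B$. Let $\Fam$ be the countable family of all non-empty finite sums $f=\sum a_ih_{p_i}$ with $p_i\in P$ and rational $a_i>0$. The \emph{differential} of $f$ at $x$ is the function
$$D_xf(v):=-\sum a_i\la\log_xp_i,v\ra$$
on $T_x$. By the first variation formula, $D_xf(\log_xy)$ is the initial derivative of $f$ along the geodesic $[0,1]\to B$ from $x$ to $y$. Hence
\begin{equation}\label{eq:convex}
f(y)\geq f(x)+D_xf(\log_xy)\,.
\end{equation}
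The density of the rational multiples of $\log_x(P)$ in $T_x$ gives:

\begin{lem}\label{lem:approx}
Let $x$ be a point in a small space $B$.
\begin{enumerate}
\item For $u_1,\dots,u_m\in T_x$ and $\eta>0$, there is $f\in\Fam$ with $|D_xf(v)+\sum\la u_i,v\ra|\leq\eta|v|$ for all $v\in T_x$.
\item If finitely many $f_j\in\Fam$ satisfy $D_xf_j(v)<0$ for the same $v$, then there is $y\in B$ with $f_j(y)<f_j(x)$ for all $j$.
\end{enumerate}
\end{lem}

\section{Cones without poles}\label{sec:cones}

\subsection{Concave functions}
The first lemma is the usual construction of the gradient.

\begin{lem}\label{lem:gradient}
Let $\psi$ be a Lipschitz, concave, positively homogeneous function on a cone $C$. Then $\psi\leq\la w,\cdot\ra$ for some $w\in C$. In particular, if $C$ has no pole and $\psi\geq0$, then $\psi=0$.
\end{lem}

\begin{proof}
The strongly concave function $\psi-\frac12|\cdot|^2$ has a maximum point $w$. Restricting it to the ray through $w$, we get $\psi(w)=|w|^2$. Along the geodesic $\gamma:[0,1]\to C$ from $w$ to any $u$, concavity and the $\CAT(0)$ inequality give
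$$\psi(\gamma_t)\geq\psi(w)+t\big(\psi(u)-|w|^2\big),\qquad
\tfrac12|\gamma_t|^2\leq\tfrac12|w|^2+t\big(\la w,u\ra-|w|^2\big)+O(t^2)\,.$$
Hence $\psi(u)\leq\la w,u\ra$. If $\psi\geq0$, then $w$ is either a pole or $0$.
\end{proof}

\begin{lem}\label{lem:affine}
Let $C$ be a cone without poles. If there is a non-zero, Lipschitz, positively homogeneous function $\varphi$ on $C$ which is affine on all geodesics, then $C$ has a direct factor $\R$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:gradient}, we have $\varphi\leq\la w,\cdot\ra$ and $-\varphi\leq\la w',\cdot\ra$ for some $w,w'$. The sum $\la w,\cdot\ra+\la w',\cdot\ra$ is non-negative, so it vanishes by the same lemma. Hence $\varphi=\la w,\cdot\ra$ and $w\neq0$. Evaluating the sum at $w$ and at $w'$ gives $|w|^2=-\la w,w'\ra=|w'|^2$. So the rays through $w$ and $w'$ form a line, and its two Busemann functions add up to zero. It follows that the two asymptotic rays from any point of $C$ form a parallel line. Thus $C$ splits, by \cite[Theorem II.2.14]{BH}.
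\end{proof}

\subsection{The role of the dimension}
For a cone $C$, let $\Phi$ be the closure of the set $\{\la v,\cdot\ra:|v|=1\}$ in the topology of pointwise convergence. It is a compact space of $1$-Lipschitz, concave, positively homogeneous functions.

\begin{lem}\label{lem:jung}
If $C$ is separable and finite-dimensional, then $0\notin\Phi$.
\end{lem}

\begin{proof}
Let $\dim C\leq n$, with $n\geq1$, and assume $0\in\Phi$. Using a dense sequence in $C$, we inductively choose unit vectors $v_l$ such that $\la v_l,u\ra\to0$ for all $u\in C$, and $\la v_l,v_m\ra\geq-\frac1{2n}$ for all $m<l$. The set $\{v_l\}$ has diameter at most $\sqrt{2+1/n}$. By (D3), it lies in a ball of radius less than $1$ around some point $c$. But $d(c,v_l)^2=1+|c|^2-2\la c,v_l\ra$ converges to $1+|c|^2$, a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We may assume $C\neq\{0\}$. Every $u\in C$ defines a continuous function $\hat u(\varphi)=\varphi(u)$ on $\Phi$. The finite sums $\hat u_1+\dots+\hat u_m$ form a convex cone in the Banach space of continuous functions on $\Phi$. If one of these sums is negative everywhere, then rescaling the $u_i$ proves the theorem.

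Otherwise, the Hahn--Banach theorem separates this convex cone from the open cone of negative functions. We obtain a Radon probability measure $\lambda$ on $\Phi$ with
$$\psi(u):=\int_\Phi\varphi(u)\,d\lambda(\varphi)\geq0\qquad\text{for all }u\in C\,.$$
By Lemma \ref{lem:gradient}, $\psi=0$. Let $u$ be the midpoint between $u'$ and $u''$. The function $\varphi\mapsto2\varphi(u)-\varphi(u')-\varphi(u'')$ is continuous and non-negative on $\Phi$, and its integral is zero. So it vanishes on the support of $\lambda$. Hence any $\varphi$ in this support is affine on geodesics. By Lemma \ref{lem:jung}, $\varphi\neq0$. By Lemma \ref{lem:affine}, $C$ has a factor $\R$, contrary to the assumption.
\end{proof}

\section{Cells and charts}\label{sec:cells}

\subsection{Cells}
Let $B$ be a small space, and let $f=(f_0,\dots,f_k)$ be a tuple of functions in $\Fam$.

\begin{defn}
The \emph{web} $W(f)$ is the set of all $x\in B$ for which there is no $y\in B$ with $f_j(y)<f_j(x)$ for all $j$. The \emph{cell} $C(f)$ is the set of points of $W(f)$ which do not lie in the web of any non-empty proper subtuple.
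\end{defn}

Webs are closed, and $W(f)$ contains the webs of all subtuples. So $C(f)$ is open in $W(f)$. We consider the Lipschitz map
$$F:=(f_1-f_0,\dots,f_k-f_0):B\to\R^k\,.$$
For $t=(t_1,\dots,t_k)\in\R^k$ we put $t_0=0$ and
$$M_t:=\max_j(f_j-t_j),\qquad M_t^j:=\max_{i\neq j}(f_i-t_i)\,.$$
The function $M_t$ is strongly convex. Its minimum point $s(t)$ depends continuously on $t$. Let $O(f)$ be the open set of all $t\in\R^k$ with $\min M_t^j<\min M_t$ for every $j$. For $k=0$, this set is $\R^0$.

\begin{lem}\label{lem:cell}
The map $F:C(f)\to O(f)$ is a homeomorphism with inverse $s$. In particular, $C(f)$ and $O(f)$ are empty if $k>\dim B$.
\end{lem}

\begin{proof}
For $k=0$ this is clear. Let $k\geq1$ and $x\in C(f)$. For $t=F(x)$ we have
\begin{equation}\label{eq:Mt}
f_j(y)-t_j=f_0(x)+f_j(y)-f_j(x)\,.
\end{equation}
By the definition of $C(f)$, this implies $s(t)=x$ and $t\in O(f)$.

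Conversely, let $t\in O(f)$ and $x=s(t)$. If $f_j(x)-t_j<M_t(x)$ for some $j$, then $M_t^j=M_t$ near $x$. Then $x$ is a local, hence global, minimum point of the convex function $M_t^j$. This contradicts $t\in O(f)$. So all the values $f_j(x)-t_j$ agree, which means $F(x)=t$. Now \eqref{eq:Mt} shows $x\in C(f)$.
\end{proof}

\subsection{Sharp points}
A point $x\in B$ is \emph{sharp} for $f$ if
\begin{equation}\label{eq:sharp}
\max_j\big(f_j(y)-f_j(x)\big)\geq d(x,y)\qquad\text{for all }y\in B\,.
\end{equation}
The set $K(f)$ of sharp points is a closed subset of $W(f)$.

\begin{lem}\label{lem:sharp}
The set $K(f)$ is compact and contained in $S_k$, and $F$ is biLipschitz on $K(f)$. If $g$ is a Lipschitz convex function on a closed ball $B'\subset B$, then $g=(\varphi-\psi)\circ F$ on $K(f)\cap B'$, for some convex functions $\varphi,\psi:\R^k\to\R$.
\end{lem}

\begin{proof}
Let $x,y\in K(f)$. By \eqref{eq:sharp}, applied at both points, one of the differences $f_j(y)-f_j(x)$ is at least $d(x,y)$, and one is at most $-d(x,y)$. Hence $|F(y)-F(x)|\geq d(x,y)$. So $K(f)$ is complete and biLipschitz equivalent to a bounded subset of $\R^k$. Thus it is compact.

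Differentiating \eqref{eq:sharp}, we get $\max_jD_xf_j(v)\geq|v|$ for all $v\in T_x$. A pole $v$ would satisfy $D_xf_j(v)\leq0$ for all $j$, so $x$ is interior. On a Euclidean factor of $T_x$, the $k+1$ functions $D_xf_j$ are linear. If this factor had dimension greater than $k$, it would contain a vector $v\neq0$ with $D_xf_1(v)=\dots=D_xf_k(v)=0$ and $D_xf_0(v)\leq0$. This is impossible, so $x\in S_k$.

Finally, let $g$ be $L$-Lipschitz, and put
$$\varphi(t):=\inf_{B'}(g+L\cdot M_t),\qquad\psi(t):=\inf_{B'}L\cdot M_t\,.$$
Since $M_t(y)$ is jointly convex in $(y,t)$, both functions are convex. Let $x\in K(f)\cap B'$ and $t=F(x)$. By \eqref{eq:Mt} and \eqref{eq:sharp}, $M_t(y)\geq M_t(x)+d(x,y)$. Hence both infima are attained at $x$, and $\varphi(t)-\psi(t)=g(x)$.
\end{proof}

\begin{prop}\label{prop:cover}
Every $x\in S_k\setminus S_{k-1}$ lies in $K(f)\cap C(f)$ for some $f\in\Fam^{k+1}$.
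\end{prop}

\begin{proof}
Write $T_x=\R^k\times C$. The cone $C$ is separable and finite-dimensional, and it has no factor $\R$. It has no pole, since a pole of $C$ is a pole of $T_x$. By Theorem \ref{thm:cone}, there are $u_i\in C$ with $-\sum_i\la u_i,c\ra\geq2|c|$ for all $c\in C$.

Let $e_0,\dots,e_k\in\R^k$ be the vertices of a regular simplex with center $0$ and inradius $2$; for $k=0$ let $e_0=0$. Consider the functions
$$\ell_j(v):=-\la e_j,v\ra-\sum_i\la u_i,v\ra$$
on $T_x$. For $v=(a,c)$, we have $\max_j\ell_j(v)\geq2|a|+2|c|\geq2|v|$. Moreover, $\ell_i(-e_j)=\la e_i,e_j\ra<0$ for $i\neq j$. By Lemma \ref{lem:approx}(1), there are $f_0,\dots,f_k\in\Fam$ such that
$$\max_jD_xf_j(v)\geq|v|\ \text{ for all }v,\qquad D_xf_i(-e_j)<0\ \text{ for }i\neq j\,.$$
The first property and \eqref{eq:convex} give $x\in K(f)$. By the second property and Lemma \ref{lem:approx}(2), $x$ is not in the web of a proper subtuple.
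\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{thm:strat}]
In a small space, Lemma \ref{lem:sharp} and Proposition \ref{prop:cover} show that $S_k$ is the union of the countably many sets $K(f)$, where $f$ has at most $k+1$ entries. Lemma \ref{lem:sharp} provides the charts. For general $X$, we intersect these sets with the open balls of a countable covering as in Section \ref{sec:prel}. Each such intersection is a countable union of compact sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Let $U$ be an open ball such that the corresponding closed ball is small. By Proposition \ref{prop:cover}, $U$ is the union of the countably many $\sigma$-compact sets $U\cap K(f)\cap C(f)$. By Baire's theorem, one of them contains a non-empty set $V$ which is open in $X$. Then $F(V)$ is open in $\R^k$ by Lemma \ref{lem:cell}, and $F:V\to F(V)$ is a chart of the required kind by Lemma \ref{lem:sharp}. The union of all such sets $V$ is open and dense.
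\end{proof}

\section{Negligibility of the boundary}\label{sec:boundary}

\subsection{The deformation}
In a convex body, the center of mass of a measure with full support is an interior point. We use the same principle.

\begin{proof}[Proof of Theorem \ref{thm:deform}]
Let $4r(x)$ be the supremum of all $r\leq\frac12$ such that $\bar B_r(x)$ is $\CAT(1)$. The function $r$ is positive and Lipschitz. Fix a dense sequence $(p_i)_{i\geq1}$ in $X$. For $t\in[0,1]$, let $H_t(x)$ be the minimum point of the strongly convex function
$$G_{x,t}:=h_x+t\sum_i2^{-i}\max\{0,r(x)-d(x,p_i)\}\cdot h_{p_i}$$
on $\bar B_{3r(x)}(x)$. For $y=H_t(x)$, we have $h_x(y)\leq G_{x,t}(x)\leq\frac t2r(x)^3$. Hence $d(x,y)\leq\frac12r(x)$ and $H_0=\mathrm{id}$. If $(x',t')$ converges to $(x,t)$, then $G_{x',t'}$ converges to $G_{x,t}$ uniformly on $\bar B_{2r(x)}(x)$, and this ball eventually contains $H_{t'}(x')$. So $H$ is continuous.

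Let $t>0$, and assume that $v$ is a pole of $T_y$. Since $y$ is a minimum point, the differential of $G_{x,t}$ at $y$ is non-negative on $T_y$. Its value at $v$ is a sum, with positive coefficients, of the non-positive numbers $-\la\log_yp,v\ra$, where $p$ runs through $x$ and all $p_i\in B_{r(x)}(x)$. So all these numbers vanish. By continuity, $\la\log_yz,v\ra=0$ for all $z$ in the neighborhood $B_{r(x)}(x)$ of $y$. Hence $\la\cdot,v\ra$ vanishes on $T_y$, which contradicts $v\neq0$. Thus $y\in\Int X$.

If $X$ is $\CAT(0)$, we choose $a_i>0$ so small that $g=\sum a_ih_{p_i}$ and the sum of the local Lipschitz constants converge on bounded sets. We let $H_t(x)$ be the minimum point of $h_x+tg$ on $X$. The preceding argument applies. Now $H_t$ is a resolvent of the convex function $g$, and so it is $1$-Lipschitz \cite{Mayer}.
\end{proof}

\subsection{Dimension and measure}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
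If $\dim T_x\leq k$ and $T_x$ has a factor $\R^k$, then $T_x=\R^k$, by (D1). Hence an interior point $x$ with $\dim T_x\leq k$ lies in $\Reg_k\cup S_{k-1}$. By Theorem \ref{thm:strat}, $\Hm^k(S_{k-1})=0$, and $\Hm^k$ is $\sigma$-finite on $S_k\supset\Reg_k$.

Let $U$ be a non-empty open set of dimension $n<\infty$. By (D1), it contains a compact set $K$ of dimension $n$. Theorem \ref{thm:deform}, applied to $U$, provides maps $K\to\Int U$ with arbitrarily small fibers. Pulling back fine open covers of the images, we see that $\dim K\leq\dim\Int U$. By (D5), $\Hm^n(\Int U)>0$. Hence $\Hm^n(U\cap\Reg_n)>0$, and $\Int U$ has Hausdorff dimension $n$. Since $X$ is a countable union of such sets $U$, the statements on dimension and positivity follow.

It remains to see that $\Reg_k$ is a Borel set in a small space. Enumerate $P=\{p_1,p_2,\dots\}$, and consider the matrices
$$\big(\la\log_xp_i,\log_xp_j\ra\big)_{i,j\leq m}\,.$$
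Their entries are semicontinuous functions of $x$. These matrices are all positive semidefinite, with maximal rank $k$, if and only if $T_x$ is isometric to a closed convex cone spanning $\R^k$. If this cone is not all of $\R^k$, it carries a non-zero, non-negative linear function, and so it has a pole by Lemma \ref{lem:gradient}. Therefore $\Reg_k$ is the intersection of a Borel set with the $\sigma$-compact set of interior points.
\end{proof}

\section{Geodesic completeness}\label{sec:complete}

\subsection{Points without local homology}

\begin{lem}\label{lem:homology}
Let $U$ be an FCBA space of dimension $n$, with $1\leq n<\infty$. The set of interior points at which the local homology vanishes has $\Hm^{n-1}$-measure zero.
\end{lem}

\begin{proof}
Let $x\in\Int U\setminus S_{n-2}$. By (D1), $T_x=\R^{n-1}\times C$, where $C$ is the cone over a discrete, possibly empty set $D$. Since $T_x$ has no pole, $D$ is not a single point. So the join $\Sigma_x=\Sph^{n-2}*D$ has non-zero reduced homology, and the local homology at $x$ is non-zero by \eqref{eq:kramer}. Finally, $\Hm^{n-1}(S_{n-2})=0$, by Theorem \ref{thm:strat}.
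\end{proof}

\subsection{Conclusions}
If one geodesic cannot be extended, then the geodesics which come to an end fill an open set. Their endpoints are too numerous to lie in the interior.

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Assume (1). Every direction is arbitrarily close to the direction of a geodesic, and the latter has an antipode. So there are no poles, and (2) holds. This step does not use local compactness. Clearly, (2) implies (3).

Assume (3), and let $x\in X$. Choose $\rho>0$ such that $\bar B_{3\rho}(x)$ is compact and small. It suffices to extend the geodesic $px$ beyond $x$, for every $p$ with $0<d(p,x)<\rho$. Let $A$ be the union of $\{p\}$ and all geodesics of length $\rho$ starting at $p$. This set is compact. If $x\in A$, we are done, by the uniqueness of geodesics. Otherwise, the open set
$$U:=B_\rho(p)\setminus A$$
is non-empty. It has some finite dimension $n\geq1$.

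Let $Z$ be the set of all $z\in U$ such that $pz$ cannot be extended beyond $z$. For $y\in U$, take a longest geodesic $pz$ in $\bar B_\rho(p)$ which contains $y$. Since $y\notin A$, it is shorter than $\rho$, and $z\notin A$. Hence $z\in Z$. Thus $U$ is contained in the image of the Lipschitz map $Z\times[0,1]\to X$ which parametrizes the geodesics $pz$. By (D5), $\Hm^n(Z\times[0,1])>0$. Therefore
$$\Hm^{n-1}(Z)>0\,.$$

Let $z\in Z$, and choose a point $p'\neq z$ on $pz$ in a small ball around $z$. No geodesic starting at $p'$ runs through $z$ and continues, since it would extend $pz$. So the geodesic contraction to $p'$ contracts the punctured ball. Thus the local homology vanishes at all points of $Z$. By Lemma \ref{lem:homology}, $\Hm^{n-1}(Z\cap\Int X)=0$. Hence $\Hm^{n-1}(U\cap\partial X)>0$, in contradiction to (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:appl}]
A GCBA space is locally finite-dimensional \cite{LN} and has no boundary. By Lemma \ref{lem:homology}, in each open set of finite dimension $n\geq1$, the points without local homology form an $\Hm^{n-1}$-null set. This property is preserved by locally biLipschitz homeomorphisms. It implies condition (3) of Theorem \ref{thm:complete}, because boundary points have no local homology. This proves the first statement.

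Let $X$ be topologically homogeneous. By Theorem \ref{thm:measure} and \eqref{eq:kramer}, some point has non-zero local homology. Hence all points have, and $\partial X$ is empty. By Theorem \ref{thm:manifold}, some point is a manifold point. Hence all points are.
\end{proof}

\section{The top-dimensional part}\label{sec:top}

\subsection{Cells of maximal dimension}
In this section, $n\geq1$ and $B$ is a small space of dimension at most $n$.

\begin{lem}\label{lem:topcell}
For $f\in\Fam^{n+1}$, the cell $C(f)$ consists of interior points. The set $\Reg_n\cap C(f)$ is dense and has full $\Hm^n$-measure in $C(f)$.
\end{lem}

\begin{proof}
Let $z\in C(f)$. There are $a>0$ and points $y_j$ with $f_i(y_j)\leq f_i(z)-a$ for all $i\neq j$. Assume that $T_z$ has a pole $v$. Then $D_zf_j(v)\leq0$ for all $j$. So there is a point $q$, at some distance $d>0$ from $z$, with $f_j(q)\leq f_j(z)+\frac12ad$ for all $j$.

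Let $q_j$ be the point with parameter $\frac d2$ on the geodesic $[0,1]\to B$ from $q$ to $y_j$. By convexity, $f_i(q_j)\leq f_i(z)$ for $i\neq j$. Moreover, $h_q(q_j)\leq\frac18d^2$. Consider
$$M:=\max\big\{f_0-f_0(z),\dots,f_n-f_n(z),\,h_q-\tfrac18d^2\big\}\,.$$
The maximum of the first $n+1$ entries is positive outside of its unique minimum point $z$, and the last entry is positive at $z$. So $\min M>0$. If any one entry is omitted, the minimum becomes non-positive, as the points $q_j$ and $z$ show. Hence $O(f_0,\dots,f_n,h_q)$ is non-empty. This contradicts Lemma \ref{lem:cell}.

The statement on the measure now follows from Theorem \ref{thm:measure}. It implies density, since the Lipschitz map $F$ sends open subsets of $C(f)$ onto open subsets of $\R^n$.
\end{proof}

\subsection{Almost regular simplices}
Vectors $u_0,\dots,u_n$ in a cone form a \emph{$\delta$-frame} if, for all $i\neq j$,
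$$\big||u_j|-1\big|<\delta\qquad\text{and}\qquad\la u_i,u_j\ra>-\tfrac1n-\delta\,.$$
The frame is \emph{balanced} if $\min_j\la u_j,v\ra\leq0$ for every $v$.

\begin{lem}\label{lem:frame}
For every $\eta>0$ there is $\delta=\delta(n,\eta)\in(0,\eta)$ with the following property. If $(u_j)$ is a balanced $\delta$-frame in a cone of dimension at most $n$, and $v$ is a unit vector, then:
\begin{enumerate}
\item $\sum_j\la u_j,v\ra<\eta$.
\item If $\sum_j\la u_j,v\ra>-\delta$, then $\big|\sum_j\la u_j,v\ra^2-\frac{n+1}n\big|<\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an ultralimit of counterexamples with $\delta\to0$. By (D2), we obtain a cone of dimension at most $n$ and unit vectors $v,u_0,\dots,u_n$ in it. The $u_j$ are balanced and satisfy $\la u_i,u_j\ra\geq-\frac1n$. It suffices to show that $\sum\la u_j,v\ra\leq0$, and that equality implies $\sum\la u_j,v\ra^2=\frac{n+1}n$.

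For every $c$, some $j$ satisfies $d(c,u_j)^2\geq1+|c|^2$. So the set $\{u_j\}$ has circumradius $1$ and circumcenter $0$. Its diameter is at most $\sqrt{2+2/n}$. By the equality case of (D3), the $u_j$ are the vertices of a regular Euclidean simplex with center $0$. The rays through this simplex form a copy $E$ of $\R^n$.

The function $\la\cdot,v\ra$ is concave and positively homogeneous on $E$, and $\sum u_j=0$. Hence $\sum\la u_j,v\ra\leq0$. In the case of equality, this function is affine on the simplex, and therefore linear on $E$. Its norm is then $1$, by (D4). For a linear function of norm $1$, the squares of its values at the $u_j$ add up to $\frac{n+1}n$.
\end{proof}

Consider a tuple $f\in\Fam^{n+1}$ of the form $f_j=c_jh_{p_j}$. Let $V_\delta(f)$ be the set of all $y\in B$ at which the vectors $u_j(y):=c_j\log_yp_j$ form a $\delta$-frame. This set is open, by the semicontinuity of angles. We equip $\R^n$ with the Euclidean norm
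$$\|t\|:=\sqrt{\tfrac n{n+1}}\cdot\operatorname{dist}\big((0,t_1,\dots,t_n),\,\R\cdot(1,\dots,1)\big)\,.$$

\begin{prop}\label{prop:almost}
For every $\epsilon>0$ there is $\delta>0$, depending only on $n$ and $\epsilon$, such that $F$ is $(1+\epsilon)$-biLipschitz on $C(f)\cap V_\delta(f)$.
\end{prop}

\begin{proof}
For a small $\eta>0$, set $\delta_1=\delta(n,\eta)$ and $\delta=\delta(n,\delta_1)$. Let $y\neq z$ be points of $C(f)\cap V_\delta(f)$. The frames at $y$ and $z$ are balanced, by Lemma \ref{lem:approx}(2). Let $v\in T_y$ and $v'\in T_z$ be the unit directions of the geodesics $yz$ and $zy$. By \eqref{eq:convex},
$$a_j:=-\la u_j(y),v\ra\;\leq\;\Delta_j:=\frac{f_j(z)-f_j(y)}{d(y,z)}\;\leq\;b_j:=\la u_j(z),v'\ra\,.$$
Lemma \ref{lem:frame}(1) gives $-\delta_1<\sum a_j\leq\sum b_j<\delta_1$. Hence $|\sum\Delta_j|<\eta$ and $\sum|\Delta_j-a_j|<2\eta$. Moreover, Lemma \ref{lem:frame}(2) applies at $y$ and gives $|\sum a_j^2-\frac{n+1}n|<\eta$. So $\|F(z)-F(y)\|/d(y,z)$ is arbitrarily close to $1$ if $\eta$ is small.
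\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{thm:top}(1) and (2)]
We may work in a small space $B$. Let $x\in\Reg_n$. Choose $p_j\in P$ and rational $c_j>0$ such that the vectors $u_j(x)\in T_x=\R^n$ are close to the vertices of a regular simplex inscribed in the unit sphere. Then $x\in V_\delta(f)$. Since $0$ lies in the convex hull of the $u_j(x)$, inequality \eqref{eq:convex} gives $x\in W(f)$. Since $D_xf_i(-u_j(x))<0$ for $i\neq j$, we have $x\in C(f)$. Thus the countably many sets $C(f)\cap V_\delta(f)$ cover $\Reg_n$. Statement (1) follows from Lemma \ref{lem:cell} and Proposition \ref{prop:almost}.

Let $\varphi$ be a Lipschitz map from a measurable subset of $\R^n$ to $B$. By \cite{Ldiff}, at almost every point $a$ the map $\varphi$ has a differential, which is a linear map onto a Euclidean subspace of $T_{\varphi(a)}$. By the area formula \cite{Kirchheim}, the set where this differential does not exist or has rank less than $n$ has an $\Hm^n$-null image. At all other points of the image, the tangent cone contains $\R^n$. These points are interior, by (D4). Statement (2) now follows from Theorem \ref{thm:measure}.
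\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
We may assume that all $X_l$ are $\CAT(1)$. Then $X$ is $\CAT(1)$ and $\dim X\leq n$, by (D2). Fix $\epsilon>0$, and choose $\delta$ as in Proposition \ref{prop:almost}.

Let $B=\bar B_{1/2}(x)$, and let $K$ be a compact subset of $B_{1/2}(x)\cap C(f)\cap V_\delta(f)$. Approximating $x$ and the $p_j$, we obtain balls $B^l\subset X_l$ converging to $B$ and tuples $f^l$ on $B^l$ converging uniformly to $f$. The minima which define $O(f^l)$ converge uniformly on the compact set $F(K)$. So $F(K)\subset O(f^l)$ for large $l$. By the uniqueness of minimum points, the maps $s^l$ converge to $s$ uniformly on $F(K)$. Hence the compact sets $K^l:=s^l(F(K))\subset C(f^l)$ converge to $K$.

For large $l$, the set $K^l$ lies in the open ball and, by the semicontinuity of angles, in $V_\delta(f^l)$. So $K$ and $K^l$ are both $(1+\epsilon)$-biLipschitz equivalent to $F(K)$. With Lemma \ref{lem:topcell}, we obtain
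$$\Hm^n(K^l\cap\Reg_n(X_l))=\Hm^n(K^l)\geq(1+\epsilon)^{-2n}\,\Hm^n(K)\,.$$

By the previous proof and inner regularity, for every $a<\Hm^n(\Reg_n(X))$ there are finitely many disjoint sets $K$ of this kind with total measure greater than $a$. The corresponding sets $K^l$ are disjoint for large $l$. Summing up, and letting $\epsilon\to0$, finishes the proof.
\end{proof}

\section{Dimension of the singular set}\label{sec:dim}

\subsection{Point classes}
In this section, $n\geq1$ and $B$ is a compact small space of dimension at most $n$. We use Alexander--Spanier cohomology with integer coefficients. For open $Y\subset B$, we have $H_c^n(Y)=H^n(B,B\setminus Y)$.

Let $z\in\Reg_n\cap Y$. The map $\log_z:B\to T_z=\R^n$ sends only $z$ to $0$. We define the \emph{point class} $c_z\in H^n_c(Y)$ as the pullback, under this map, of a generator of $H^n(\R^n,\R^n\setminus\{0\})$. It comes from the corresponding class of any smaller neighborhood of $z$.

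\begin{lem}\label{lem:degree}
Let $f\in\Fam^{n+1}$ and $z\in\Reg_n\cap C(f)$. The restriction of $\log_z$ to the $n$-manifold $C(f)$ has local degree $\pm1$ at $z$.
\end{lem}

\begin{proof}
The functions $L_j:=D_zf_j$ are linear on $\R^n$. Since $z\in W(f)$, they are not all negative on any vector. So there is a non-trivial relation $\sum\lambda_jL_j=0$ with $\lambda_j\geq0$. Since $z\in C(f)$, any $n$ of them are negative on a common vector, by \eqref{eq:convex}. So all $\lambda_j$ are positive in every such relation. Hence the space of all linear relations is one-dimensional, and the $L_j$ span the dual space. Therefore $\min_jL_j(v)<0<\max_jL_j(v)$ for $v\neq0$, and $L:=(L_1-L_0,\dots,L_n-L_0)$ is invertible.

Let $y\in C(f)\setminus\{z\}$. By \eqref{eq:convex},
$$\ell_j:=L_j(\log_zy)\;\leq\;\Delta_j:=f_j(y)-f_j(z)\,.$$
Some $\ell_j$ is positive. Some $\Delta_j$ is non-positive, since $y\in W(f)$. So every vector on the segment between $(\ell_j)$ and $(\Delta_j)$ has a positive and a non-positive coordinate. Thus the linear homotopy between $L\circ\log_z$ and $F-F(z)$ has no zero on $C(f)\setminus\{z\}$. The claim follows from Lemma \ref{lem:cell}.
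\end{proof}

\begin{prop}\label{prop:generate}
For every open $Y\subset B$, the group $H_c^n(Y)$ is generated by the classes $c_z$ with $z\in\Reg_n\cap Y$.
\end{prop}

\begin{proof}
Since $B$ is contractible, we may assume that $N:=B\setminus Y$ is non-empty. A given class in $H_c^n(Y)$ comes from $H_c^n(Y')$, where $Y'=\{x:d(x,N)>\epsilon\}$ for some $\epsilon>0$.

Choose finitely many $p_i\in P$ and a partition of unity $(\chi_i)$ subordinate to the balls $B_{\epsilon/2}(p_i)$. Let $q(x)$ be the minimum point of $\sum\chi_i(x)h_{p_i}$. Then $q$ is a continuous map from $B$ to the web $W$ of the tuple $(h_{p_i})$. Comparing the values at $q(x)$ and at $x$, we find $i$ with $\chi_i(x)>0$ and $d(q(x),p_i)<\frac\epsilon2$. So $d(x,q(x))<\epsilon$, and the geodesic homotopy from the identity to $q$ keeps $N$ outside of $Y'$. Hence the map $H^n_c(Y')\to H_c^n(Y)$ factors through the restriction to $H_c^n(W\cap Y')$. It remains to show that this last group is generated by restrictions of point classes.

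Order the non-empty subtuples of $(h_{p_i})$ by increasing length. Let $W_l$ be the intersection of $Y'$ with the union of the first $l$ webs, so that $W_0=\emptyset$. The set $M:=W_l\setminus W_{l-1}$ is open in $W_l$ and in a cell. Consider the exact sequence
$$H_c^n(M)\longrightarrow H_c^n(W_l)\longrightarrow H_c^n(W_{l-1})\,.$$
By Lemma \ref{lem:cell}, the first group vanishes unless $M$ is homeomorphic to an open subset of $\R^n$. In that case, it is generated by local orientation classes, one at an arbitrary point of each component. By Lemma \ref{lem:topcell}, these points $z$ can be taken in $\Reg_n$. By Lemma \ref{lem:degree}, the images of these generators are the restrictions of $\pm c_z$. Induction on $l$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:hopf}
Let $N\subset B$ be closed. Every continuous map $\varphi:N\to\Sph^{n-1}$ extends to $B\setminus D$, for some finite set $D\subset\Reg_n\setminus N$.
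\end{cor}

\begin{proof}
Let $o\in H^n(B,N)$ be the coboundary of the pullback, under $\varphi$, of the fundamental class. By Proposition \ref{prop:generate}, $o$ is a linear combination of the classes $c_z$, with $z$ in a finite set $D\subset\Reg_n\setminus N$. So $o$ vanishes in $H^n(B\setminus D,N)$. By Hopf's extension theorem \cite{Dowker}, this class is the only obstruction to extending $\varphi$ over a paracompact space of dimension at most $n$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:top}(3)]
The statement is local, so it suffices to treat $Z:=B\setminus\Reg_n$. We have to extend a given continuous map $\varphi:A\to\Sph^{n-1}$, defined on a closed subset $A$ of $Z$, over $Z$; see \cite{HW}.

A partition of unity provides a map to $\Sph^{n-1}$, defined on an open neighborhood $V$ of $A$ in $B$, whose restriction to $A$ is uniformly close to $\varphi$. By Borsuk's homotopy extension theorem, we may replace $\varphi$ by this map. The open set $Y:=V\cup(B\setminus\bar A)$ contains $Z$. The set $N:=\bar A\cap Y\subset V$ is closed in $Y$ and contains $A$.

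Take a countable, locally finite cover of $Y$ by open sets $G_i$ which have compact closures in $Y$ and frontiers of dimension at most $n-1$. The union $E$ of these frontiers is closed in $Y$, and $\dim E\leq n-1$. So $\varphi|_N$ extends over $N\cup E$.

The complement of $N\cup E$ in $Y$ is the disjoint union of the open sets
$$Y_i:=G_i\setminus(N\cup E\cup G_1\cup\dots\cup G_{i-1})\,.$$
Their frontiers are compact subsets of $N\cup E$. By Corollary \ref{cor:hopf}, our map extends from the frontier of $Y_i$ over $\bar Y_i\setminus\Reg_n$. By local finiteness, these extensions combine to a continuous map on $Y\setminus\Reg_n=Z$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{exmp}
Start with a segment. At step $l$, attach to the finite tree obtained so far finitely many segments of length at most $2^{-l}$ and total length $1$, at a $2^{-l}$-dense set of points. The completion $X$ of the union is a compact tree with dense boundary and without manifold points, and $\mu_X(X)=\infty$. The boundary of $X\times\R^{n-1}$ has dimension $n-1$, so Theorem \ref{thm:top}(3) is sharp.
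\end{exmp}

\begin{exmp}
Attach a ray to $\R$ at every rational point. The resulting tree is FCBA and geodesically complete. Its manifold part misses the original line, which has positive canonical measure.
\end{exmp}

\begin{exmp}
A unit segment with $l$ attached segments of length $\frac1l$ has volume $2$. As $l\to\infty$, these trees converge to the unit segment. Thus the inequality in Theorem \ref{thm:semi} can be strict.
\end{exmp}

\begin{exmp}
Following \cite[Example 4.2]{LN}, glue a line to every point of a tree of infinite Hausdorff dimension. The result is a non-separable, one-dimensional $\CAT(0)$ space without boundary, which contains a non-rectifiable tree. The interior of the compact convex set $\prod_i[-\frac1i,\frac1i]\subset\ell^2$ contains a Hilbert cube, so it is not a countable union of finite-dimensional compact sets. Hence neither separability nor finite dimension can be dropped.
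\end{exmp}

\end{document}
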